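\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand\bE{\mathbb{E}}
\newcommand\bN{\mathbb{N}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cK{\mathcal{K}}
\newcommand\cX{\mathcal{X}}
\newcommand\ep{\varepsilon}

\begin{document}

\title[Frequency sums at every accuracy]
{The space complexity of multivariate frequency sums in insertion-only streams, at every accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the memory needed to approximate the sum
$$
G(x)=\sum_{i=1}^n g(x_i),\qquad x_i\in\bN_0^d,\quad \sum_{i=1}^n|x_i|\le m,
$$
within a factor $1\pm\ep$ in one pass over an insertion-only stream. The function $g\ge0$ is arbitrary, apart from $g(0)=0$. The answer is an explicit modulus of continuity of $g$ in a word metric on $\bZ^d$. For each fixed nonlinear $g$ the upper and lower bounds agree up to a factor $O(\log^8(2nm))$ and a change of $n,m,\ep$ by constant factors. No power of $\ep$ is lost, and the upper bound is attained by one linear sketch whose form does not depend on $g$.

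We apply the result to decreasing functions and to affinities between two streams. For example, the negative moment $\sum_{x_i\ne0}x_i^{-p}$ has space complexity
$$
\min\big\{n,\ m,\ \ep^{-2/(1+p)}m^{p/(1+p)}\big\}
$$
up to logarithmic factors. This closes a gap of $1/\ep$ left by Braverman and Chestnut.
\end{abstract}

\maketitle

\section{Introduction}

Consider a stream of at most $m$ updates, each of which names one of $n$ items and one of $d$ labels. Let $x_i\in\bN_0^d$ record how often item $i$ has occurred with each label. We find the number of bits that a one-pass randomized algorithm needs in order to approximate the frequency sum
\begin{equation}\label{sum}
G(x)=\sum_{i=1}^n g(x_i)
\end{equation}
within a factor $1\pm\ep$. Our only conditions are
\begin{equation}\label{cond}
g:\bN_0^d\to[0,\infty),\qquad g(0)=0 .
\end{equation}

The problem goes back to Alon, Matias and Szegedy \cite{AMS}, who studied $g(a)=a^p$ and asked for the space complexity of other functions of the frequencies. For $d=2$ the sums \eqref{sum} include all decomposable distances between two streams, and Guha and Indyk asked which distances can be sketched (see \cite[Question 5]{IITK} and \cite{GIM}).

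The closest earlier results concern $d=1$. Braverman and Ostrovsky \cite{BO} characterized the increasing functions for which polylogarithmic space suffices. Braverman, Chestnut, Woodruff and Yang \cite{BCWY} characterized the functions for which subpolynomial space suffices, with the exception of a class that they call nearly periodic. Both results are zero-one laws. They do not give the space needed by an intractable function, nor its dependence on $\ep$. For decreasing functions, Braverman and Chestnut \cite{BC} found the space up to a factor $\ep^{-1}$ and logarithms. Theorem \ref{main} below gives the space for every $g$, in any fixed number of variables, with the correct dependence on $\ep$.

To see why the dependence on $\ep$ needs a different argument, recall the usual reduction to heavy hitters \cite{IW,BOrec}. One finds the items that carry about an $\ep^2$ fraction of a subsampled sum, and estimates $g$ at each of them with relative error $\ep$. This pays for the accuracy twice. On the other side, a lower bound that hides one heavy item cannot detect the effect of many small changes. We replace both arguments by a single inequality. Suppose that $G(x)$ is of order $\lambda$. An item of frequency $a$ uses up a share $c(a)$ of the available items, updates and mass. Let $\rho$ be the word metric in which a step $\pm b$ has length $\sqrt{c(b)}$. We show that $S\ge\ep^{-2}$ bits are enough essentially if and only if
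\begin{equation}\label{model}
|g(a)-g(a')|\le C\ep\lambda\Big(\bar c+\sqrt{S\bar c}\;\rho(a-a')\Big),\qquad \bar c=c(a)\vee c(a'),
\end{equation}
whenever $\bar c$ is bounded and $S\rho(a-a')^2$ is small. For sufficiency, we decompose the error over dyadic sampling rates. The errors of individual items then form a martingale, and \eqref{model} bounds its square function. For necessity, we split a shortest path from $a$ to $a'$ into large and small steps. A large step is handled by a strong data processing inequality. Small steps are handled in groups, by hiding the same change in many items at once.

Much is known for particular functions. For the moments we refer to \cite{Indyk,IW,Ganguly} for algorithms and to \cite{BJKS,CKS,Woodruff,WZ} for lower bounds. Pettie and Wang \cite{PW} sketch every L\'evy--Khintchine exponent, also in several variables. Our data structure is not new: it is CountSketch \cite{CCF} on nested random samples \cite{IW}, with the telescoping estimator of \cite{BOrec}. What is new in the upper bound is the decoding and its analysis. Short signed combinations of frequencies, which define $\rho$, already appear in the \textsf{ShortLinearCombination} problem of \cite{BCWY}. Li, Nguyen and Woodruff \cite{LNW} reduced algorithms that tolerate deletions to linear sketches. That reduction does not apply to insertion-only algorithms, for which our lower bound holds. Unlike \cite{BC,BCWY}, we do not consider several passes.

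The complexity parameter and Theorem \ref{main} are stated in Section 2. Section 3 contains the estimates behind both directions of \eqref{model}, and Section 4 deduces the theorem from them. In Section 5 we evaluate the parameter for decreasing functions and for affinities between two streams.

We close with notation. We write $\bN=\{1,2,\dots\}$, $\bN_0=\bN\cup\{0\}$ and $[n]=\{1,\dots,n\}$, and we use $\vee$ and $\wedge$ for maximum and minimum. For $a=(a^1,\dots,a^d)\in\bZ^d$ put $|a|=\sum_r|a^r|$, and let $\cX_m=\{a\in\bN_0^d:|a|\le m\}$. The logarithm $\log$ has base $2$. Entropy $\mathrm{Ent}$, mutual information $I$ and relative entropy $\mathrm{KL}$ are defined with the natural logarithm. For probability vectors $P,Q$ we set $H^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$, and recall that $H^2(P,Q)\le \mathrm{KL}(P\|Q)$. The letter $C$ stands for absolute constants, which may change from line to line. Any dependence is shown, as in $C(g)$.

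\section{Main results}

Throughout, $g$ satisfies \eqref{cond} and $n,m\in\bN$. An update $(i,r)\in[n]\times[d]$ increases $x_i^r$ by one. A real number $y$ is a \emph{correct answer} for a value $G$ if $|y-G|\le\ep G$.

\begin{definition}
An \emph{algorithm with $S$ bits} has at most $2^S$ states and free access to a random variable $\omega$. Its initial state is a function of $\omega$. Each new state is a function of $\omega$, the position in the stream, the old state and the update. Its output is a function of $\omega$ and the final state. We denote by $S_g(n,m,\ep)$ the least $S\in\bN_0$ for which some algorithm with $S$ bits returns a correct answer for $G(x)$ with probability at least $2/3$, on every stream of at most $m$ updates.
\end{definition}

A \emph{linear sketch} stores a random seed and the image of $x$ under a homomorphism, determined by the seed, from $(\bZ^d)^n$ to a finite abelian group. Its size includes the seed. It can also be maintained under deletions, provided that the final frequencies satisfy $x_i\in\bN_0^d$ and $\sum_i|x_i|\le m$. We do not charge for the computation of the output from the sketch.

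For $\lambda>0$ define the \emph{cost} of a frequency $a\in\bN_0^d$ by
$$
c(a)=c_\lambda(a):=\frac{1_{a\ne0}}{n}+\frac{|a|}{m}+\frac{g(a)}{\lambda}.
$$
Thus $\sum_i c(x_i)\le3$ if $G(x)\le\lambda$. For $z\in\bZ^d$ define
$$
\rho(z)=\rho_\lambda(z):=\min\Big\{\sum_{j=1}^k\sqrt{c(b_j)}\ :\ k\ge0,\ \ z=\sum_{j=1}^k\pm b_j,\ \ b_j\in\cX_m\setminus\{0\}\Big\}.
$$
The minimum exists because $\cX_m$ is finite and every step has length at least $n^{-1/2}$. The function $\rho$ is even and subadditive, and
\begin{equation}\label{rholow}
\rho(z)^2\ge\frac1n\vee\frac{|z|}{m},\qquad z\ne0 .
\end{equation}

\begin{definition}\label{defK}
Let $\ep>0$. For $\lambda>0$ and $a,a'\in\cX_m$ put
$$
\bar c:=c_\lambda(a)\vee c_\lambda(a'),\qquad \Delta:=\frac{|g(a)-g(a')|}{\ep\lambda}.
$$
The triple $(\lambda,a,a')$ is \emph{admissible} if $\bar c\le3$ and $\Delta>\bar c$. We define
$$
\cK_g(n,m,\ep):=\sup\frac{1\wedge(\Delta^2/\bar c)}{\rho_\lambda(a-a')^2},
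$$
where the supremum runs over the admissible triples and is zero if there are none.
\end{definition}

The parameter $\cK_g$ is nonincreasing in $\ep$, and $\cK_g\le n\wedge m$ by \eqref{rholow}. Since $g\ge0$, every triple satisfies
\begin{equation}\label{trivial}
\Delta\le\bar c/\ep .
\end{equation}
In particular $\cK_g=0$ for $\ep\ge1$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following statements hold for all $d,n,m\in\bN$, all $\ep\in(0,1/4]$ and all $g$ satisfying \eqref{cond}.

(i) We have
$$
\cK_g(n,m,C\ep)\le C\big(S_g(4n,10m,\ep)+\ep^{-2}\big).
$$

(ii) For each $s\ge1$ there is a linear sketch of at most $Csd^4\log^8(2nm)$ bits, depending only on $d,n,m,s$, with the following property. If $\cK_g(n,m,\ep/C)\le s$, then a correct answer for $G(x)$ can be computed from the sketch with probability at least $2/3$.

(iii) If $g$ is not linear, then
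$$
\ep^{-2}\wedge n\wedge m\le C(g)\big(1+S_g(n,m,\ep)\big).
$$
\end{theorem}

A linear $g$ is handled exactly by $d$ counters. For any other $g$, part (iii) and the bound $\cK_g\le n\wedge m$ absorb the term $\ep^{-2}$ in (i). This gives the following two-sided estimate.

\begin{corollary}\label{cor}
If $g$ is not linear, $n\ge4$, $m\ge10$ and $\ep\in(0,1/4]$, then
$$
\frac{\cK_g(\lfloor n/4\rfloor,\lfloor m/10\rfloor,C\ep)}{C(g)}\le 1+S_g(n,m,\ep)\le Cd^4\log^8(2nm)\big(1+\cK_g(n,m,\ep/C)\big).
$$
\end{corollary}

\begin{remark}
Fix a nonlinear $g$. If some insertion-only algorithm uses $S$ bits for the parameters $(4n,10m,\ep/C)$, then by Theorem \ref{main} the sketch in (ii), with $C(g)(1+S)\log^8(2nm)$ bits, works for $(n,m,\ep)$. In this sense, neither forbidding deletions nor designing the data structure for $g$ can save more than a polylogarithmic factor, however small $\ep$ is.
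\end{remark}

\begin{remark}
(i) Streams of $m$ updates $\pm1$, with frequencies of either sign, are included by taking $d=2$ and letting $g(a)$ depend only on $a^1-a^2$.

(ii) Suppose that $\sqrt g$ extends to an even subadditive function on $\bZ^d$. Then $|\sqrt{g(a)}-\sqrt{g(a')}|\le\sqrt\lambda\,\rho(a-a')$. Hence $\Delta\le2\ep^{-1}\sqrt{\bar c}\,\rho(a-a')$ and $\cK_g\le4\ep^{-2}$. This applies to $|a|^p$ for $0<p\le2$, to all real L\'evy--Khintchine exponents (compare \cite{PW}), and to the $2$-adic absolute value, which is the nearly periodic example of \cite{BCWY}.
\end{remark}

\section{Key estimates}

In this section $\lambda>0$ is fixed, and $c=c_\lambda$, $\rho=\rho_\lambda$. We treat the upper bound first. The error of a CountSketch counter is a sum of frequencies with random signs, and we need to measure it with $\rho$. To do so we compare $\rho^2$ with a L\'evy--Khintchine exponent. We use Bourgain's theorem \cite{Bourgain}: every metric space with $N\ge2$ points admits a $1$-Lipschitz map into a Hilbert space that contracts distances by a factor of at most $C\log N$. Averaging such a map over a group is a classical device \cite{AMM}, which was brought to sketching in \cite{AKR}.

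\begin{lemma}\label{type}
Let $b_j\in\bN_0^d$ satisfy $\sum_j|b_j|\le m$, and let $\sigma_j$ be pairwise independent uniform signs. Then
$$
\bE\Big[\rho\Big(\sum_j\sigma_jb_j\Big)^2\wedge1\Big]\le Cd^2\log^2(2m)\sum_jc(b_j).
$$
\end{lemma}

\begin{proof}
The function $\bar\rho(z):=\min_{k\in\bZ^d}\rho(z+2mk)$ defines an invariant metric on $\Gamma=(\bZ/2m\bZ)^d$. If $|z|\le m$ and $k\ne0$, then $\rho(z+2mk)\ge1$ by \eqref{rholow}. Thus $\bar\rho(z)\ge\rho(z)\wedge1$ for $|z|\le m$.

Let $F$ be Bourgain's map for $(\Gamma,\bar\rho)$, and put
$$
\psi(z):=\frac1{|\Gamma|}\sum_{u\in\Gamma}\|F(u+z)-F(u)\|^2 .
$$
Then $\psi\le\bar\rho^2\le Cd^2\log^2(2m)\,\psi$. By Parseval's identity,
$$
\psi(z)=\sum_\theta\mu_\theta\,(1-\cos(\theta\cdot z)),\qquad \mu_\theta\ge0,
$$
where $\theta$ runs over $\frac\pi m\{0,\dots,2m-1\}^d$. For a fixed $\theta$, choose $t_j\in[-\pi,\pi]$ congruent to $\theta\cdot b_j$ modulo $2\pi$. Then
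$$
\bE\Big(1-\cos\sum_j\sigma_jt_j\Big)\le\frac12\sum_jt_j^2\le\frac{\pi^2}4\sum_j(1-\cos t_j).
$$
Summing over $\theta$ gives $\bE\psi(\sum_j\sigma_jb_j)\le\frac{\pi^2}4\sum_j\psi(b_j)$. Since $\psi(b_j)\le c(b_j)$ and $|\sum_j\sigma_jb_j|\le m$, the claim follows.
\end{proof}

We now describe one copy of the sketch. Let $s\ge1$ and let $C_0$ be a large absolute constant. Put
$$
L=\lceil\log n\rceil+7,\qquad R=\lceil C_0\log(2n)\rceil,
$$
and let $B$ be the least power of two exceeding $C_0sL^2d^2\log^2(2m)$. For $0\le\ell<L$ and $r\in[R]$ take mutually independent random maps
$$
\eta_\ell:[n]\to\{0,1\},\qquad h_{\ell r}:[n]\to[B],\qquad \sigma_{\ell r}:[n]\to\{-1,1\},
$$
each with uniform and pairwise independent values. Each map has a seed of $C\log(nB)$ bits. Define nested samples by $A_0=[n]$ and $A_{\ell+1}=\{i\in A_\ell:\eta_\ell(i)=1\}$. The sketch consists of the counters
$$
T_{\ell r}(v)=\sum_{i\in A_\ell,\ h_{\ell r}(i)=v}\sigma_{\ell r}(i)\,x_i,\qquad v\in[B].
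$$
They are stored modulo $2m+1$, which determines them.

\begin{theorem}\label{upper}
Suppose that $\cK_g(n,m,\ep)\le s$. There is a function $\hat G_\lambda$ of the sketch such that, whenever $G(x)\le\lambda$,
$$
P\big(|\hat G_\lambda-G(x)|>200\,\ep\lambda\big)\le1/10 .
$$
\end{theorem}

\begin{proof}
\textbf{Step 1} (the estimator). For $i\in A_\ell$ put $y_{\ell r}(i)=\sigma_{\ell r}(i)T_{\ell r}(h_{\ell r}(i))$, and let
$$
\delta_\ell:=\tfrac12(2^\ell sL)^{-1/2}<1 .
$$
Call $a\in\cX_m$ a \emph{candidate} for $(\ell,i)$ if $\rho(a-y_{\ell r}(i))\le\delta_\ell$ for more than half of the indices $r$. Two candidates share such an index, so their distance is at most $2\delta_\ell$. Let $\hat x_{\ell i}$ be a candidate of least cost, with ties broken by a fixed rule, and let $\hat x_{\ell i}=0$ if there is no candidate. Define
$$
\hat G_\lambda:=\sum_{\ell=0}^{L-1}2^\ell\sum_{i\in A_\ell}(1-2\eta_\ell(i))\,g(\hat x_{\ell i}).
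$$
With $x_i$ in place of $\hat x_{\ell i}$, this sum telescopes to $G(x)-2^L\sum_{i\in A_L}g(x_i)$. Hence, if $A_L$ is empty,
\begin{equation}\label{error}
\hat G_\lambda-G(x)=\sum_{\ell=0}^{L-1}2^\ell\sum_{i\in A_\ell}(1-2\eta_\ell(i))\,e_{\ell i},\qquad e_{\ell i}:=g(\hat x_{\ell i})-g(x_i).
\end{equation}

\textbf{Step 2} (good events). Write $c_i=c(x_i)$, so that $\sum_ic_i\le3$. Consider the events
\begin{align*}
E_1&=\{A_L=\emptyset\},\\
E_2&=\Big\{\sum_{i\in A_\ell}c_i\le300L2^{-\ell}\ \text{ for all }\ell<L\Big\},\\
E_3&=\{2^\ell c_i\le300\ \text{ for all }\ell<L,\ i\in A_\ell\},\\
E_4&=\{x_i\text{ is a candidate for }(\ell,i)\ \text{ for all }\ell<L,\ i\in A_\ell\}.
\end{align*}
Each of the first three fails with probability at most $1/100$. For $E_1$ this follows from $n2^{-L}\le1/128$. For $E_2$, apply Markov's inequality to $\sum_\ell2^\ell\sum_{i\in A_\ell}c_i$. For $E_3$, note that $i$ reaches the first level with $2^\ell c_i>300$ with probability at most $c_i/300$.

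Now fix maps $\eta_\ell$ for which $E_2$ holds, and let $i\in A_\ell$. Up to sign, $y_{\ell r}(i)-x_i$ is the sum of $\sigma_{\ell r}(j)x_j$ over those $j\in A_\ell\setminus\{i\}$ with $h_{\ell r}(j)=h_{\ell r}(i)$. Apply Lemma \ref{type} given $h_{\ell r}$, and then average over $h_{\ell r}$. We get
$$
P\big(\rho(y_{\ell r}(i)-x_i)>\delta_\ell\big)\le\frac{Cd^2\log^2(2m)}{\delta_\ell^2}\cdot\frac{300L2^{-\ell}}B\le\frac14
$$
if $C_0$ is large. These events are independent for different $r$. By Hoeffding's inequality, $P(E_2\setminus E_4)\le nLe^{-R/8}\le1/100$. So $E:=E_1\cap\dots\cap E_4$ has probability at least $0.96$.

\textbf{Step 3} (the square function). On $E_4$ we have $c(\hat x_{\ell i})\le c_i\le3$ and
$$
s\rho(\hat x_{\ell i}-x_i)^2\le2^{-\ell}/L<1 .
$$
If the triple $(\lambda,x_i,\hat x_{\ell i})$ is not admissible, then $\Delta\le c_i$. If it is admissible, then $1\wedge(\Delta^2/c_i)\le2^{-\ell}/L$ because $\cK_g\le s$. In both cases
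\begin{equation}\label{ebound}
e_{\ell i}^2\le\ep^2\lambda^2\big(c_i^2+2^{-\ell}c_i/L\big).
\end{equation}
Let $\tilde e_{\ell i}=e_{\ell i}$ if $i\in A_\ell$, $2^\ell c_i\le300$ and \eqref{ebound} holds, and let $\tilde e_{\ell i}=0$ otherwise. Let $W$ be the sum in \eqref{error} with $\tilde e_{\ell i}$ in place of $e_{\ell i}$. Then $W=\hat G_\lambda-G(x)$ on $E$.

The variable $\tilde e_{\ell i}$ is determined by $\eta_0,\dots,\eta_{\ell-1}$ and the maps $h_{\ell r},\sigma_{\ell r}$. The signs $1-2\eta_\ell(i)$ are uniform and pairwise independent. So the terms of $W$ are orthogonal, and
$$
\bE W^2=\sum_{\ell,i}4^\ell\,\bE\tilde e_{\ell i}^2\le\ep^2\lambda^2\sum_i\ \sum_{\ell<L:\ 2^\ell c_i\le300}\Big(2^\ell c_i^2+\frac{c_i}L\Big)\le601\,\ep^2\lambda^2\sum_ic_i .
$$
Thus $P(|W|>200\ep\lambda)\le1803/40000<0.05$, which completes the proof.
\end{proof}

The rest of this section prepares the lower bound. We need two facts from information theory, and we include their short proofs. The first is a special case of entropy contraction for matroids \cite{CGM}. The second is a weak form of the subadditivity of the Hellinger distance, in the spirit of \cite{Jayram}.

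\begin{lemma}\label{subset}
Let $X$ be a uniformly random $w$-element subset of a finite set $V$, and let $J$ be a uniformly random $K$-element subset of $X$. If $M$ is a function of $X$, then $I(M;J)\le\frac Kw\mathrm{Ent}(M)$.
\end{lemma}

\begin{proof}
List $X$ in random order as $y_1,\dots,y_w$, and take $J=\{y_1,\dots,y_K\}$. Put $\gamma_k=I(M;y_k\mid y_1,\dots,y_{k-1})$. Then $I(M;J)\le\gamma_1+\dots+\gamma_K$ and $\gamma_1+\dots+\gamma_w\le\mathrm{Ent}(M)$. So it suffices to show that $\gamma_k$ is nondecreasing.

Let $k<w$, $Y=(y_1,\dots,y_{k-1})$ and $N=|V|-k+1$. By exchangeability $\gamma_k=I(M;y_{k+1}\mid Y)$. Expanding $I(M,y_k;y_{k+1}\mid Y)$ in two ways gives
$$
\gamma_{k+1}-\gamma_k=I(y_k;y_{k+1}\mid M,Y)-I(y_k;y_{k+1}\mid Y).
$$
The last term equals $\ln\frac N{N-1}$. Given $(M,Y)$, the points $y_k$ and $y_{k+1}$ are distinct and have the same law $p$ on a set of $N$ points. The product $p\otimes p$ gives mass $1-\sum_yp(y)^2\le1-1/N$ to the pairs of distinct points. Hence the first term on the right is at least $\ln\frac N{N-1}$.
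\end{proof}

\begin{lemma}\label{chain}
Let $P$ and $Q$ be the laws of two Markov chains $M_0,\dots,M_k$ on a finite set, with the same starting point and with kernels $P_j$ and $Q_j$. Put
$$
H_j^2=H^2\big(P_j(M_{j-1},\cdot),Q_j(M_{j-1},\cdot)\big),\qquad h=\sum_j\bE_PH_j^2 .
$$
Then $P(E)\le2Q(E)+76h$ for every event $E$.
\end{lemma}

\begin{proof}
Work under $P$, and let $\xi_j=\sqrt{Q_j/P_j}\,(M_{j-1},M_j)-1$. Given the past, $\xi_j$ has mean $-H_j^2/2$ and second moment at most $H_j^2$. Therefore
$$
N:=\sum_j(\xi_j+H_j^2/2),\qquad T:=\sum_j(\xi_j^2+H_j^2/2)
$$
satisfy $\bE N^2\le h$ and $\bE T\le3h/2$. Outside an event of probability at most $64h+12h$ we have $|N|\le1/8$ and $T\le1/8$. There $|\xi_j|<1/2$ for all $j$, and the likelihood ratio of the path satisfies
$$
\frac12\ln\frac QP=\sum_j\ln(1+\xi_j)\ge\sum_j(\xi_j-\xi_j^2)=N-T\ge-\frac14 .
$$
So $P\le2Q$ on these paths.
\end{proof}

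From now on $\ep\le1/4$. An algorithm is called \emph{reliable} on a class of streams if on each of them it returns a correct answer with probability at least $0.99$. If one number is a correct answer for two values $G_0$ and $G_1$, then
\begin{equation}\label{both}
|G_1-G_0|\le\ep(G_0+G_1),\qquad\text{and hence}\qquad |G_1-G_0|\le3\ep G_0 .
\end{equation}
To \emph{add $b$ on a set $X$} means to feed the algorithm, in a fixed order, the $|X||b|$ updates that increase $x_i$ by $b$ for all $i\in X$.

The next lemma deals with small steps. It is a version of one-way multiparty set disjointness \cite{BJKS,CKS} with $K$ common items instead of one. As in \cite{BCWY,WZ}, the last player knows where the common items are.

\begin{lemma}\label{small}
Suppose that an algorithm with $S\ge\ep^{-2}$ bits is reliable on streams with $4n$ items and at most $10m$ updates. Let $K\in\bN$ and $u\in\bN_0^d$ satisfy
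\begin{equation}\label{moderate}
K|u|\le8m,\qquad Kg(u)\le8\lambda .
\end{equation}
Let $b_1,\dots,b_k\in\cX_m\setminus\{0\}$, $z=\sum_jb_j$ and $r=\sum_j\sqrt{c(b_j)}$. If $KSr^2\le10^{-3}$, then
$$
|g(u+z)-g(u)|\le31\,\ep\lambda/K .
$$
\end{lemma}

\begin{proof}
Put $w_j=\big\lceil\big(r\sqrt{c(b_j)}\big)^{-1}\big\rceil$. Since $\big(r\sqrt{c(b_j)}\big)^{-1}\ge r^{-2}\ge K$, we have
\begin{equation}\label{weights}
w_j\ge K,\qquad \sum_jw_jc(b_j)\le2,\qquad \sum_j\frac1{w_j}\le r^2 .
\end{equation}
In particular $\sum_jw_j\le2n$, $\sum_jw_j|b_j|\le2m$ and $\sum_jw_jg(b_j)\le2\lambda$.

Choose uniformly at random disjoint sets $J,U_1,\dots,U_k\subset[4n]$ with $|J|=K$ and $|U_j|=2w_j-K$. Given these, choose independent $w_j$-element sets $X_j\subset U_j\cup J$ in one of two ways. Under $P$, the set $X_j$ is uniform among those disjoint from $J$. Under $Q$, it is uniform among those containing $J$. The stream adds $b_j$ on $X_j$ for $j=1,\dots,k$, and then adds $u$ on $J$. Its length is at most $10m$, and each phase has the same length under $P$ and $Q$. The value of $G$ under $P$ and under $Q$ is, respectively,
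$$
G_0=Kg(u)+\sum_jw_jg(b_j)\le10\lambda,\qquad G_1=Kg(u+z)+\sum_j(w_j-K)g(b_j).
$$

Let $M_j$ be the state after phase $j$. Given $\omega,J,U_1,\dots,U_k$, these states form a Markov chain under both laws. In the notation of Lemma \ref{chain}, we claim that
\begin{equation}\label{hell}
\bE_PH_j^2\le4KS/w_j ,
\end{equation}
where the expectation is also over $\omega,J,U_1,\dots,U_k$.

Under $P$, condition on $\omega$, on $U_i$ and $X_i$ for $i<j$, and on $V=U_j\cup J$. Then $M_{j-1}$ is fixed, while $J$ is a uniform $K$-element subset of $V$. For a $w_j$-element set $X\subset V$, let $\phi(X)$ be the state reached from $M_{j-1}$ by adding $b_j$ on $X$. Let $\Pi$ be the law of $\phi(X)$ for uniform $X$. The kernel $Q_j(M_{j-1},\cdot)$ is the law of $\phi(X)$ given $J\subset X$. So Lemma \ref{subset} gives
$$
\bE_J\,\mathrm{KL}\big(Q_j(M_{j-1},\cdot)\,\|\,\Pi\big)\le KS/w_j .
$$
The set $V\setminus X$ also has $w_j$ elements, and applying the lemma to it gives the same bound for $P_j$. Now \eqref{hell} follows from $H^2\le\mathrm{KL}$ and the triangle inequality for $H$.

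Let $E$ be the event that the output is a correct answer for $G_0$. It is determined by $\omega$, $J$ and $M_k$, in the same way under both laws. We apply Lemma \ref{chain} conditionally and average. By \eqref{weights} and \eqref{hell},
$$
0.99\le P(E)\le2Q(E)+304KSr^2\le2Q(E)+0.304 .
$$
Hence $Q(E)>0.01$, so some number is a correct answer for both $G_0$ and $G_1$. By \eqref{both},
$$
K|g(u+z)-g(u)|\le30\ep\lambda+K\sum_jg(b_j)\le30\ep\lambda+K\lambda r^2\le31\ep\lambda ,
$$
because $Kr^2\le1/S\le\ep$.
\end{proof}

A single large step leads to the problem of estimating the intersection of two sets, studied in \cite{Woodruff,PSW}. As in \cite{HLPS}, we use the strong data processing inequality for the binary symmetric channel (see \cite{AG} and \cite[Chapter 33]{PoWu}). It reads as follows. Let $Z$ be uniform on $\{0,1\}^K$, and let $Y$ be obtained by flipping the bits of $Z$ independently with probability $(1-\tau)/2$. If $M$ and $Y$ are independent given $Z$, then
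\begin{equation}\label{sdpi}
I(M;Y)\le\tau^2I(M;Z).
\end{equation}

\begin{lemma}\label{large}
Let $K,N\in\bN$ and $u,b\in\bN_0^d$. Suppose that an algorithm with $S$ bits is reliable on streams with $2KN$ items and $KN|b|+K|u|$ updates. If
\begin{equation}\label{tau}
16\ep\le\tau\le1,\qquad \tau^2K\ge160,\qquad \tau^2S\le N,
\end{equation}
then
$$
|g(u+b)-g(u)-g(b)|\le\frac{16\ep}\tau\big(Ng(b)+g(u)\big).
$$
\end{lemma}

\begin{proof}
Identify the items with $[N]\times[K]\times\{0,1\}$. Let $Z_1,\dots,Z_N\in\{0,1\}^K$ be independent and uniform. Add $b$ on all items $(l,i,Z_{li})$, and let $M$ be the resulting state. Next choose $l\in[N]$ uniformly, choose $Y\in\{0,1\}^K$, and add $u$ on the items $(l,i,Y_i)$, $i\in[K]$. If $Y$ and $Z_l$ agree in $t$ places, then
$$
G=G_t:=KNg(b)+Kg(u)+tD,\qquad D:=g(u+b)-g(u)-g(b).
$$

Under $P$, let $Y$ be uniform and independent of everything else. Under $Q$, obtain $Y$ from $Z_l$ as in \eqref{sdpi}. The output is a function of $(\omega,l,M,Y)$. The relative entropy of the $Q$-law of this vector with respect to its $P$-law is
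$$
I_Q(M;Y\mid\omega,l)\le\frac{\tau^2}N\sum_{l=1}^NI(M;Z_l\mid\omega)\le\frac{\tau^2S}N\le1 .
$$
Here we used \eqref{sdpi} and the independence of the $Z_l$. By Pinsker's inequality, the two laws of the output are within $0.71$ in total variation.

The mean of $t$ is $K/2$ under $P$ and $(1+\tau)K/2$ under $Q$. By Chebyshev's inequality, under either law $t$ differs from its mean by more than $\tau K/8$ with probability at most $16/(\tau^2K)\le0.1$. Let $E$ be the event that the output is a correct answer for $G_{t_0}$ for some integer $0\le t_0\le K/2+\tau K/8$. Then $P(E)\ge0.89$, and so $Q(E)\ge0.18$. Also, with $Q$-probability at least $0.89$, the output is a correct answer for some $G_{t_1}$ with $K/2+3\tau K/8\le t_1\le K$. These two events intersect, so \eqref{both} gives
$$
\frac{\tau K}4|D|\le2\ep K\big(Ng(b)+g(u)+|D|\big).
$$
Since $2\ep\le\tau/8$, the last term can be absorbed on the left.
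\end{proof}

We combine the two lemmas along a path. Put $C_1=2\cdot10^4$ and $\kappa=1/(2C_1)$.

\begin{theorem}\label{path}
Let $\ep\le\kappa$, and suppose that an algorithm with $S\ge\ep^{-2}$ bits is reliable on streams with $4n$ items and at most $10m$ updates. Let $0<\bar c\le3$, and let $a\in\cX_m$ satisfy $c(a)\le\bar c$. Let $b_1,\dots,b_k\in\cX_m\setminus\{0\}$, and suppose that $r=\sum_j\sqrt{c(b_j)}$ satisfies
\begin{equation}\label{short}
Sr^2\le\kappa^2\big(1\wedge\ep^{-2}\bar c\big).
\end{equation}
Then
\begin{equation}\label{pathbound}
\Big|g\Big(a+\sum_jb_j\Big)-g(a)\Big|\le C_1\ep\lambda\big(\bar c+\sqrt{S\bar c}\;r\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $K=\lceil1/\bar c\rceil$, so that $1\le K\bar c\le4$. Since $S\ge\ep^{-2}$, \eqref{short} gives $r^2\le\kappa^2\bar c$. Call $u\in\bN_0^d$ \emph{moderate} if $|u|\le2m\bar c$ and $g(u)\le2\lambda\bar c$. A moderate point satisfies \eqref{moderate}. Put $r_0=(1000KS)^{-1/2}$. A step $b_j$ is \emph{small} if $\sqrt{c(b_j)}\le r_0/2$, and \emph{large} otherwise.

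\textbf{Step 1} (small steps). Collect the small steps greedily into groups whose total length lies in $[r_0/2,r_0]$, with at most one shorter group left over. There are at most $1+2r/r_0\le1+64\sqrt{KS}\,r$ groups. By Lemma \ref{small}, adding the sum of a group to a moderate point changes $g$ by at most $31\ep\lambda/K$. The sum of these bounds over all groups is at most
\begin{equation}\label{smalltotal}
31\ep\lambda\big(\bar c+64\sqrt{S\bar c}\;r\big).
\end{equation}

\textbf{Step 2} (large steps). Let $b$ be a large step and let $u$ be moderate. We apply Lemma \ref{large} with
$$
N=\Big\lceil\frac1{Kc(b)}\Big\rceil,\qquad \tau=\frac1{100\sqrt{KSc(b)}} .
$$
Since $Kc(b)\le Kr^2\le4\kappa^2\le1$, we have $1\le KNc(b)\le2$. Hence
$$
2KN\le4n,\qquad KN|b|+K|u|\le10m,\qquad Ng(b)+g(u)\le10\lambda/K ,
$$
and also $\tau^2S\le N$. Because $b$ is large, $KSc(b)>1/4000$ and $\tau<1$. By \eqref{short},
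$$
\tau^2K\ge\frac{10^{-4}}{\kappa^2}\ge160,\qquad \tau^2\ge\frac{10^{-4}\ep^2}{4\kappa^2}\ge(16\ep)^2 .
$$
So \eqref{tau} holds, and
$$
|g(u+b)-g(u)-g(b)|\le\frac{160\ep\lambda}{\tau K}\le16000\,\ep\lambda\sqrt{S\bar c\,c(b)} .
$$
Moreover $g(b)\le\lambda c(b)\le\ep\lambda\sqrt{S\bar c\,c(b)}$, since $c(b)\le\bar c$ and $\ep^2S\ge1$. Therefore
\begin{equation}\label{largeone}
|g(u+b)-g(u)|\le16001\,\ep\lambda\sqrt{S\bar c}\,\sqrt{c(b)} .
\end{equation}

\textbf{Step 3.} Start at $a$, and add the groups and the large steps one at a time. The bounds \eqref{smalltotal} and \eqref{largeone} add up to at most the right side of \eqref{pathbound}. So it remains to check that every point $u$ reached in this way is moderate. First,
$$
|u|\le|a|+m\sum_jc(b_j)\le m\bar c+mr^2\le2m\bar c .
$$
Second, if all earlier points are moderate, then by \eqref{short}
$$
g(u)\le g(a)+C_1\ep\lambda\big(\bar c+\sqrt{S\bar c}\;r\big)\le\lambda\bar c\,(1+C_1\ep+C_1\kappa)\le2\lambda\bar c .
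$$
The claim follows by induction.
\end{proof}

\section{Proof of Theorem \ref{main}}

By taking the median of a constant number of independent copies, any algorithm with success probability $2/3$ can be made reliable at the cost of a constant factor in space. Since $\cK_g$ is monotone in $\ep$, we may prove the three parts with different constants.

\medskip
\textbf{(i)} If $\ep>\kappa$, then $4C_1\ep>1$ and $\cK_g(n,m,4C_1\ep)=0$. So let $\ep\le\kappa$. There is a reliable algorithm for $4n$ items and $10m$ updates with $S$ bits, where
$$
\ep^{-2}\le S\le C\big(S_g(4n,10m,\ep)+\ep^{-2}\big).
$$
Let $(\lambda,a,a')$ be admissible for the accuracy $4C_1\ep$. That is, $\bar c\le3$ and
$$
\Delta=\frac{|g(a)-g(a')|}{4C_1\ep\lambda}>\bar c .
$$
Write $\varrho=\rho_\lambda(a-a')$. It suffices to prove that
\begin{equation}\label{goal}
1\wedge(\Delta^2/\bar c)\le\kappa^{-2}S\varrho^2 .
\end{equation}

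\textbf{Case 1.} Suppose that $S\varrho^2>\kappa^2(1\wedge\ep^{-2}\bar c)$. By \eqref{trivial} we have $\Delta^2/\bar c\le\ep^{-2}\bar c$, and \eqref{goal} follows.

\textbf{Case 2.} Suppose that $S\varrho^2\le\kappa^2(1\wedge\ep^{-2}\bar c)$. Take a shortest representation $a'-a=\sum_j\pm b_j$. Let $z_+$ and $z_-$ be the sums of the $b_j$ that occur with a plus sign and with a minus sign. Then $a+z_+=a'+z_-$, so this point is reached from both $a$ and $a'$ by insertions alone. The lengths of the two paths add up to $\varrho$. Applying Theorem \ref{path} to each of them, we get
$$
4\Delta\le2\bar c+\sqrt{S\bar c}\;\varrho .
$$
Since $\Delta>\bar c$, this gives $\Delta^2/\bar c\le S\varrho^2/4$, and \eqref{goal} holds again.

\medskip
\textbf{(ii)} Let $\ep'=\ep/1600$ and suppose that $\cK_g(n,m,\ep')\le s$. The sketch of Section 3 depends neither on $g$ nor on $\lambda$, so we only have to find a suitable $\lambda$ after the stream has ended. Let
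$$
\Lambda=\big\{2^jg(a):\ a\in\cX_m,\ g(a)>0,\ 0\le j\le\lceil\log n\rceil\big\}.
$$
Then $|\Lambda|\le(m+1)^dL$. If $G(x)>0$, then $\Lambda$ meets $[G(x),2G(x)]$, because $\max_ig(x_i)\le G(x)\le n\max_ig(x_i)$.

Keep $Cd\log(2nm)$ independent copies of the sketch, and let $\bar G_\lambda$ be the median of the estimators $\hat G_\lambda$. By Theorem \ref{upper}, Hoeffding's inequality and a union bound, with probability at least $2/3$ we have
\begin{equation}\label{all}
|\bar G_\lambda-G(x)|\le\ep\lambda/8\qquad\text{for all }\lambda\in\Lambda\text{ with }\lambda\ge G(x).
\end{equation}
Let $\lambda_*$ be the largest $\lambda\in\Lambda$ with $\bar G_\lambda\ge\lambda/4$. The output is $\bar G_{\lambda_*}$, or zero if there is no such $\lambda$.

Assume \eqref{all}. If $G(x)=0$, no $\lambda$ passes the test and the output is zero. If $G(x)>0$, any $\lambda\in\Lambda\cap[G(x),2G(x)]$ passes, so $\lambda_*\ge G(x)$. Then \eqref{all} gives $\lambda_*/4\le G(x)+\lambda_*/8$. Hence $\lambda_*\le8G(x)$, and the error is at most $\ep G(x)$.

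Each copy has $LRB\le Csd^2\log^6(2nm)$ counters of $Cd\log(2m)$ bits, and the seeds take no more space than this. The total is at most $Csd^4\log^8(2nm)$ bits.

\medskip
\textbf{(iii)} Since $g$ is not linear, there are $u,b\in\bN_0^d$ with $D=g(u+b)-g(u)-g(b)\ne0$. Put
$$
K=\Big\lfloor\frac n2\wedge\frac m{|u|+|b|}\Big\rfloor,\qquad
\tau=\Big(16\ep+16\ep\,\frac{g(u)+g(b)}{|D|}\Big)\vee\sqrt{\frac{160}K}.
$$
If $K=0$ or $\tau>1$, then $\ep^{-2}\wedge n\wedge m\le C(g)$. Otherwise the first two conditions in \eqref{tau} hold, while the conclusion of Lemma \ref{large} with $N=1$ is false. So every reliable algorithm has
$$
S>\tau^{-2}\ge(\ep^{-2}\wedge n\wedge m)/C(g).
$$
The constant $C(g)$ depends only on upper bounds for $|u|+|b|$ and $(g(u)+g(b))/|D|$. \qed

\section{Application to decreasing sums and affinities}

First let $d=1$, and let $g$ be nonincreasing on $\bN$ with $g(1)=1$. For $t\ge1$ put
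$$
\nu(t):=\max\Big\{\#\{i:x_i\ne0\}\ :\ x\in\bN_0^n,\ \ \sum_ix_i\le m,\ \ G(x)\le t\Big\}.
$$
By \cite[Theorems 1 and 2]{BC}, the space complexity lies between $\nu(\ep^{-1})$ and $\ep^{-1}\nu(\ep^{-1})$, up to constants and logarithms. In general neither bound is sharp for one pass.

\begin{theorem}\label{decreasing}
There are absolute constants $C$ and $\ep_0>0$ such that, for every such $g$ and every $\ep\le\ep_0$,
$$
C^{-1}\nu(\ep^{-2})\le1+S_g(n,m,\ep)\le C\nu(\ep^{-2})\log^8(2nm).
$$
If $g(a)=a^{-p}$ for $a\ge1$, where $p>0$, then $\nu(\ep^{-2})$ is comparable, with absolute constants, to
$$
n\wedge m\wedge\ep^{-2/(1+p)}m^{p/(1+p)} .
$$
\end{theorem}

\begin{proof}
Let $w(\lambda)=\max_{b\in\bN}1/c_\lambda(b)$. Then $w(\lambda)\le n\wedge m$, the function $w$ is nondecreasing, and $w(\lambda)/\lambda$ is nonincreasing. Changing $n,m,\lambda$ by bounded factors changes $w$ by a bounded factor. For $\lambda\ge1$ we have
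\begin{equation}\label{wnu}
w(\lambda)/2\le\nu(\lambda)\le3w(\lambda).
\end{equation}
The right inequality follows from $\sum_ic_\lambda(x_i)\le3$. For the left one, give the cheapest frequency to $\lfloor w(\lambda)\rfloor$ items, and note that $\nu(\lambda)\ge1$.

We claim that, for $\ep\le1/4$,
\begin{equation}\label{Kw}
w(\ep^{-2})/54\le\cK_g(n,m,\ep)\le w(\ep^{-2}).
\end{equation}
For an admissible triple we have $\rho(a-a')^{-2}\le w(\lambda)$. Also $|g(a)-g(a')|^2\le g(a)\vee g(a')\le\lambda\bar c$, because $g\le1$. So the quotient in Definition \ref{defK} is at most
$$
w(\lambda)\big(1\wedge\ep^{-2}\lambda^{-1}\big)\le w(\ep^{-2}).
$$

For the lower bound take $\lambda=\ep^{-2}\wedge n\wedge m$, $a=1$ and $a'=0$. Then $\bar c\le3/\lambda\le3$ and $\Delta=1/(\ep\lambda)$. So the triple is admissible and $\Delta^2/\bar c\ge1/3$. Let $b$ attain $w(\lambda)$. If $b<m$, then $1=(b+1)-b$ and $c(b+1)\le2c(b)$, so $\rho(1)^2\le6/w(\lambda)$. If $b\ge m$, the same bound holds because $w(\lambda)\le1$ and $\rho(1)^2\le3$. Thus $\cK_g\ge w(\lambda)/18$. Finally, if $\lambda<\ep^{-2}$, then $w(\lambda)\ge1/c(1)\ge(n\wedge m)/3\ge w(\ep^{-2})/3$. This proves \eqref{Kw}.

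The first assertion now follows from Corollary \ref{cor}, \eqref{wnu} and \eqref{Kw}; it is trivial if $n<4$ or $m<10$. The constant $C(g)$ is absolute here, since $u=b=1$ gives $|D|\ge1$ in the proof of Theorem \ref{main} (iii).

Now let $g(a)=a^{-p}$. If $\lambda\ge m$, then $b=1$ shows that $w(\lambda)$ is comparable to $n\wedge m$. If $1\le\lambda<m$, put $b_0=(m/\lambda)^{1/(1+p)}$. Then $b/m+b^{-p}/\lambda$ is at least $b_0/m$ for all $b$, and at most $3b_0/m$ for $b=\lceil b_0\rceil$. So $w(\lambda)$ is comparable to $n\wedge(m/b_0)$. Taking $\lambda=\ep^{-2}$ gives the second assertion.
\end{proof}

\begin{remark}
For $p=1$, which governs the harmonic mean of the frequencies, the complexity is $\ep^{-1}\sqrt m$ up to logarithms, as long as this is less than $n\wedge m$. The bounds of \cite{BC} are $\ep^{-1/2}\sqrt m$ and $\ep^{-3/2}\sqrt m$.
\end{remark}

Next let $d=2$, so that $x^1$ and $x^2$ are the frequency vectors of two interleaved streams. For $0<\alpha\le1/2$ consider
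$$
g_\alpha(a)=a^1+a^2+(a^1)^\alpha(a^2)^{1-\alpha}.
$$
We have $|a|\le g_\alpha(a)\le2|a|$, and the length of the stream can be counted exactly. So, up to a factor $2$ in $\ep$, approximating $G$ amounts to estimating the affinity $\sum_i(x_i^1)^\alpha(x_i^2)^{1-\alpha}$ within $\ep$ times that length. Additive approximation of divergences between two streams was studied in \cite{GIM}.

\begin{theorem}\label{affinity}
Let $\ep\le1/4$ and $N_\alpha=n\wedge m\wedge\ep^{-1/\alpha}$. Then
$$
C(\alpha)^{-1}N_\alpha\le1+S_{g_\alpha}(n,m,\ep)\le C(\alpha)N_\alpha\log^8(2nm).
$$
\end{theorem}

\begin{proof}
Take an admissible triple, and put $t=|a-a'|$, $A=\lambda\bar c$ and $\delta=t/A$. Since $g_\alpha(b)\ge|b|$, we have $|a|\vee|a'|\le A$, $\delta\le2$ and $\rho(a-a')^2\ge t/\lambda=\delta\bar c$. Moreover,
$$
|g_\alpha(a)-g_\alpha(a')|\le t+t^\alpha A^{1-\alpha}+A^\alpha t^{1-\alpha}\le5\delta^\alpha A .
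$$
Thus $\Delta\le5\delta^\alpha\bar c/\ep$, and admissibility forces $\delta>(\ep/5)^{1/\alpha}$. Since $2\alpha\le1$,
$$
\frac{\Delta^2}{\bar c\,\rho(a-a')^2}\le25\ep^{-2}\delta^{2\alpha-1}\le(5/\ep)^{1/\alpha}.
$$
Hence $\cK_{g_\alpha}(n,m,\ep)\le n\wedge m\wedge(5/\ep)^{1/\alpha}$.

Conversely, for any $\ep>0$ let $k=\lfloor n\wedge(m/2)\wedge(10\ep)^{-1/\alpha}\rfloor$. If $k\ge1$, take $\lambda=3k$, $a=(0,k)$ and $a'=(1,k)$. Then
$$
\bar c\le3,\qquad \Delta\ge\frac1{3\ep k^\alpha}>3,\qquad \rho(a-a')^2\le c((1,0))\le\frac2k .
$$
So $\cK_{g_\alpha}(n,m,\ep)\ge k/2$, which is also true if $k=0$. Both estimates now follow from Corollary \ref{cor}, the cases $n<4$ and $m<10$ again being trivial.
\end{proof}

\begin{remark}
Take $\alpha=1/2$ and two streams of equal length. Then the squared Hellinger distance between their empirical distributions can be estimated within $\ep$, in one pass and also under deletions, with $C\ep^{-2}\log^8(2nm)$ bits.
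\end{remark}

\begin{thebibliography}{99}

\bibitem{AMM}
I. Aharoni, B. Maurey, B.S. Mityagin,
Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces,
{\em Israel J. Math.} \textbf{52} (1985), 251--265.

\bibitem{AG}
R. Ahlswede, P. G\'acs,
Spreading of sets in product spaces and hypercontraction of the Markov operator,
{\em Ann. Probab.} \textbf{4} (1976), 925--939.

\bibitem{AMS}
N. Alon, Y. Matias, M. Szegedy,
The space complexity of approximating the frequency moments,
{\em J. Comput. Syst. Sci.} \textbf{58} (1999), no.1, 137--147.

\bibitem{AKR}
A. Andoni, R. Krauthgamer, I. Razenshteyn,
Sketching and embedding are equivalent for norms,
{\em Proc. STOC}, 2015.

\bibitem{BJKS}
Z. Bar-Yossef, T.S. Jayram, R. Kumar, D. Sivakumar,
An information statistics approach to data stream and communication complexity,
{\em J. Comput. Syst. Sci.} \textbf{68} (2004), no.4, 702--732.

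\bibitem{Bourgain}
J. Bourgain,
On Lipschitz embedding of finite metric spaces in Hilbert space,
{\em Israel J. Math.} \textbf{52} (1985), 46--52.

\bibitem{BC}
V. Braverman, S.R. Chestnut,
Universal sketches for the frequency negative moments and other decreasing streaming sums,
{\em Proc. APPROX/RANDOM}, 2015; arXiv:1408.5096.

\bibitem{BCWY}
V. Braverman, S.R. Chestnut, D.P. Woodruff, L.F. Yang,
Streaming space complexity of nearly all functions of one variable on frequency vectors,
{\em Proc. PODS}, 2016; arXiv:1601.07473.

\bibitem{BO}
V. Braverman, R. Ostrovsky,
Zero-one frequency laws,
{\em Proc. STOC}, 2010.

\bibitem{BOrec}
V. Braverman, R. Ostrovsky,
Recursive sketching for frequency moments,
arXiv:1011.2571.

\bibitem{CKS}
A. Chakrabarti, S. Khot, X. Sun,
Near-optimal lower bounds on the multi-party communication complexity of set disjointness,
{\em Proc. CCC}, 2003, 107--117.

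\bibitem{CCF}
M. Charikar, K. Chen, M. Farach-Colton,
Finding frequent items in data streams,
{\em Proc. ICALP}, 2002.

\bibitem{CGM}
M. Cryan, H. Guo, G. Mousa,
Modified log-Sobolev inequalities for strongly log-concave distributions,
{\em Ann. Probab.} \textbf{49} (2021), 506--525.

\bibitem{Ganguly}
S. Ganguly,
Taylor polynomial estimator for estimating frequency moments,
arXiv:1506.01442.

\bibitem{GIM}
S. Guha, P. Indyk, A. McGregor,
Sketching information divergences,
{\em Mach. Learn.} \textbf{72} (2008), 5--19.

\bibitem{HLPS}
U. Hadar, J. Liu, Y. Polyanskiy, O. Shayevitz,
Communication complexity of estimating correlations,
{\em Proc. STOC}, 2019.

\bibitem{Indyk}
P. Indyk,
Stable distributions, pseudorandom generators, embeddings, and data stream computation,
{\em J. ACM} \textbf{53} (2006), no.3, 307--323.

\bibitem{IW}
P. Indyk, D.P. Woodruff,
Optimal approximations of the frequency moments of data streams,
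{\em Proc. STOC}, 2005.

\bibitem{Jayram}
T.S. Jayram,
Hellinger strikes back: a note on the multi-party information complexity of AND,
{\em Proc. APPROX/RANDOM}, 2009.

\bibitem{LNW}
Y. Li, H.L. Nguyen, D.P. Woodruff,
Turnstile streaming algorithms might as well be linear sketches,
{\em Proc. STOC}, 2014.

\bibitem{IITK}
A. McGregor (ed.),
{\em Open problems in data streams and related topics},
IITK Workshop on Algorithms for Data Streams, 2006.

\bibitem{PSW}
R. Pagh, M. St\"ockel, D.P. Woodruff,
Is min-wise hashing optimal for summarizing set intersection?,
{\em Proc. PODS}, 2014.

\bibitem{PW}
S. Pettie, D. Wang,
A unified construction of streaming sketches via the L\'evy--Khintchine representation theorem,
arXiv:2410.17426.

\bibitem{PoWu}
Y. Polyanskiy, Y. Wu,
{\em Information theory: from coding to learning},
Cambridge University Press, 2025.

\bibitem{Woodruff}
D.P. Woodruff,
Optimal space lower bounds for all frequency moments,
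{\em Proc. SODA}, 2004.

\bibitem{WZ}
D.P. Woodruff, S. Zhou,
Separations for estimating large frequency moments on data streams,
arXiv:2105.03773.

\end{thebibliography}

\end{document}
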